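# The capacities of two-user broadcast and interference channels are uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm approximates the sum capacity of a two-receiver discrete memoryless broadcast channel, even to within a fixed additive error. The same holds for the two-user discrete memoryless interference channel, the two-user Gaussian MIMO interference channel, and the multi-receiver wiretap channel with two legitimate receivers. In particular, none of the three discrete capacity regions has a single-letter characterization with computable cardinality bounds, and no computable hierarchy of outer bounds converges to capacity. The proof is a reduction from MIP\*=RE. All channels and codes are classical: the block length of the code plays the role of the dimension of the entangled strategy.

## 1. Introduction

Ekrem and Ulukus [1] determined the secrecy capacity region of the Gaussian MIMO multi-receiver wiretap channel. They studied this special class because the general multi-receiver wiretap channel contains the general broadcast channel, whose capacity region is unknown. Finding a computable characterization of that region has been open since Cover [2], even for two receivers. The same problem is open for the two-user interference channel [3]. We show that these characterizations do not exist.

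### Previous results

*Inner and outer bounds.* The standard inner bounds are those of Marton [4] and of Han and Kobayashi [5]. Nair, Xia and Yazdanpanah [6] showed that the latter is not always tight. Huang, Liu and Liu [7] recently showed the same for Marton's bound. Both proofs exhibit a two-letter improvement. They leave open whether another formula, or a convergent sequence of outer bounds refining [8, 9], gives the capacity.

*Gaussian channels.* The MIMO broadcast channel has a log-determinant capacity formula, with or without an eavesdropper [1, 10]. The capacity of the two-user MIMO interference channel is known within a gap depending only on the numbers of antennas [11].

*Undecidability.* Capacity is uncomputable for channels with memory [12]. Exact solvability of network coding is undecidable when the network may have arbitrarily many nodes [13]. Nonlocal games have given undecidability results for entanglement-assisted communication [14, 15]. Li [16] expressed the broadcast and interference capacity regions by first-order formulas with unbounded auxiliary variables, which do not yield algorithms. None of these results decides whether the ordinary capacity of a memoryless two-user channel can be approximated.

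### New results

Rates are in nats, and capacity refers to two independent private messages and vanishing average error probability. For a memoryless channel $T(y,z|x_1,x_2)$, let $C_{\rm IC}(T)$ be the sum capacity with two separate encoders. Let $C_{\rm BC}(T)$ be the sum capacity when one encoder knows both messages and chooses both inputs. The latter is the sum capacity of an ordinary two-receiver broadcast channel, and $C_{\rm IC}\le C_{\rm BC}$.

**Theorem 1.** There is an algorithm that maps each Turing machine $\mathcal M$ to a finite channel $T$ with rational transition probabilities and a rational number $\theta$ such that:

- if $\mathcal M$ halts, then $C_{\rm IC}(T)\ge\theta+1$;
- if $\mathcal M$ does not halt, then $C_{\rm BC}(T)\le\theta$.

**Theorem 2.** There is an algorithm that maps each Turing machine $\mathcal M$ to a rational number $\theta$ and a two-user real Gaussian MIMO interference channel, with rational gain matrices, standard Gaussian noise and rational average power constraints. Its sum capacity is at least $\theta+1$ if $\mathcal M$ halts, and at most $\theta$ otherwise.

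By an *effective single-letter characterization* we mean an algorithm that produces, from the channel, finite alphabets for some auxiliary variables and a finite list of non-strict rational linear inequalities in the rates and joint entropies. The capacity region must be the closed convex hull of the nonnegative rate pairs that satisfy the list for some joint law consistent with the channel. This allows Markov and independence constraints. We also allow the formula to involve any computable number of channel uses.

**Corollary 3.** Consider two-receiver broadcast channels, two-user interference channels, or wiretap channels with two legitimate receivers in the sense of [1, Section 2]. Assume finite alphabets and rational transition probabilities.

1. No algorithm approximates the (secrecy) sum capacity within any fixed additive error.
2. Suppose an algorithm, given a channel, prints a finite or infinite list of valid rational upper bounds on its sum capacity. Then for some channel every printed bound exceeds the sum capacity by at least one nat.
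3. There is no effective single-letter characterization of the capacity region.

Statements 1 and 2 also hold for two-user Gaussian MIMO interference channels.

*Proof.* A broadcast channel is a wiretap channel whose eavesdropper sees a constant, so the wiretap case follows from the broadcast case.

Parallel copies of a channel multiply its sum capacity, and hence the gaps in Theorems 1 and 2. This gives statement 1. If statement 2 failed, a machine would be non-halting exactly when some printed bound is less than $\theta+1$. Non-halting would then be recursively enumerable.

For statement 3, consider the laws and rate pairs satisfying the inequalities together with $R_1+R_2\ge\theta+1$. This set is cut out of a compact polytope by non-strict inequalities between computable continuous functions. If it is empty, a sufficiently fine grid certifies that fact. Again non-halting would be recursively enumerable. ∎

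Marton's sum rate is computable [17]. Hence for every computable function $k(T)$, the $k(T)$-letter Marton bound falls arbitrarily far below capacity on some channels.

The alphabets and antenna numbers in our construction grow with $\mathcal M$. We make no claim about fixed small alphabets or the scalar Gaussian interference channel.

### Idea of the proof

We construct a Gaussian channel in which each direction of the space-time signal space $\mathbb R^d\otimes\mathbb R^n$ can efficiently carry the private signal of only one user. User 1 attains a certain outer bound only along eigenvectors of $D\otimes I_n$, where $D$ is a gain matrix. The eigenvectors of $D$ are not orthogonal, and their overlaps encode a nonlocal game. Large orthonormal families of eigenvectors of $D\otimes I_n$ then correspond to good $n$-dimensional strategies (Sections 2 and 3).

The main step is the converse in Section 4. Like the converse in [1], it rests on the relation between information and estimation error. It extracts approximate eigenvectors from the posterior covariance of any nearly optimal input, even if the inputs are non-Gaussian and dependent. Section 5 deduces Theorem 2. Section 6 passes to finite alphabets and a single encoder.

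## 2. From a Turing machine to a matrix

For a random matrix $W$ acting on $\mathbb R^n$ or on $\mathbb R^d\otimes\mathbb R^n$, write
$$\tau(W)=\tfrac1n\mathbb E\operatorname{tr}W,\qquad \|W\|_2^2=\tau(W^\top W).$$
The operator norm is $\|W\|$. A $d\times d$ matrix acts on $\mathbb R^d\otimes\mathbb R^n$ through the first factor. Constants in $O(\cdot)$ are computable from the game introduced below. They never depend on $n$, on an input law, or on the small parameters $\omega,s,\eta$.

A *game* has questions $x\in\{1,\dots,m\}$, answers $a\in\{1,\dots,m'\}$, a rational distribution on pairs of questions, and a set of losing tuples $(x,y,a,b)$. A *synchronous strategy* assigns to each $x$ orthogonal projections $Q_{xa}$ on some $\mathbb C^n$ with $\sum_aQ_{xa}=I$. It answers $(x,y)$ by $(a,b)$ with probability $\operatorname{tr}(Q_{xa}Q_{yb})/n$.

**Theorem (MIP\*=RE [18]; this form is contained in [19, Theorem 1.1]).** From a Turing machine $\mathcal M$ one can compute a game with the following properties. If $\mathcal M$ halts, some synchronous strategy never loses. Otherwise every synchronous strategy loses with probability at least $1/2$.

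Fix this game. Say that $(x,a)$ and $(y,b)$ *conflict* if $x=y$ and $a\ne b$, or if in either order they form a losing tuple whose question pair has positive probability. Form a graph whose vertices are the pairs that do not conflict with themselves, and whose edges are the conflicts. Number the vertices $1,\dots,d$. We may assume $d\ge1$, since otherwise $\mathcal M$ does not halt and we can output a trivial channel.

This is the standard game graph. The next lemma is a simple form of the stability results in [20].

**Lemma 4.** One can compute a rational $\alpha\in(0,1)$ such that the following hold.

(a) If $\mathcal M$ halts, there are $n$ and orthogonal projections $\Pi_v$ on $\mathbb R^n$ with $\Pi_v\Pi_w=0$ for every edge $vw$ and $\sum_v\operatorname{tr}\Pi_v=mn$.

(b) If $\mathcal M$ does not halt, then for no $n$ are there random symmetric matrices $0\preceq\Pi_v\preceq I_n$ with $\tau(\Pi_v\Pi_w)\le\alpha$ for every edge and $\sum_v\tau(\Pi_v)\ge m-2\alpha$.

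*Proof.* For (a), take a strategy that never loses and regard $\mathbb C^n$ as $\mathbb R^{2n}$. For projections, $\operatorname{tr}(QQ')=0$ implies $QQ'=0$.

For (b), suppose such matrices exist, and set $\Pi_{xa}=0$ for discarded pairs. Here the implicit constants depend only on $m,m'$. Put $\Sigma_x=\sum_a\Pi_{xa}$. Since $\Pi_{xa}^2\preceq\Pi_{xa}$,
$$\|\Sigma_x-I\|_2^2\le1-\tau(\Sigma_x)+O(\alpha).$$
Summing over $x$ shows that each left side is $O(\alpha)$. Also $\|\Pi_{xb}\Pi_{xa}\|_2^2\le\tau(\Pi_{xa}\Pi_{xb})\le\alpha$ for $a\ne b$.

Let $H_x=\sum_a a\,\Pi_{xa}$. Round each eigenvalue of $H_x$ to a nearest element of $\{1,\dots,m'\}$, and let $Q_{xa}$ be the resulting spectral projections. The identity
$$(H_x-aI)\Pi_{xa}=\sum_b(b-a)\Pi_{xb}\Pi_{xa}+a(\Sigma_x-I)\Pi_{xa}$$
gives $\|(I-Q_{xa})\Pi_{xa}\|_2\le2\|(H_x-aI)\Pi_{xa}\|_2=O(\sqrt\alpha)$. Therefore
$$Q_{xa}-\Pi_{xa}=Q_{xa}(I-\Sigma_x)+\sum_{b\ne a}Q_{xa}\Pi_{xb}-(I-Q_{xa})\Pi_{xa}$$
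has $\|\cdot\|_2$-norm $O(\sqrt\alpha)$. The random strategy $(Q_{xa})$ thus has expected losing probability $O(\sqrt\alpha)$. For small $\alpha$ this is below $1/2$, a contradiction. ∎

Choose a rational $\xi\in(0,1/10]$ with
$$(1+\xi)^3(1-\xi)^{-2}(m-\alpha)\le m-2\alpha/3.\tag{1}$$

Next choose a rational basis $\varphi_1,\dots,\varphi_d$ of $\mathbb R^d$ such that, for $v\ne w$, we have $\langle\varphi_v,\varphi_w\rangle\ne0$ exactly when $vw$ is an edge. To do so, add to the $v$th standard basis vector the combination of $\varphi_1,\dots,\varphi_{v-1}$ that makes its inner products with them $1$ on edges and $0$ on non-edges.

Define a rational matrix $D$ by
$$D\varphi_v=r_v\varphi_v,\qquad r_v=2+v\gamma,$$
where the rational $\gamma>0$ is small enough that $\|D-2I\|\le\xi$. From now on normalize the $\varphi_v$ to unit length.

**Lemma 5.** One can compute $\omega>0$ such that the following hold.

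(a) If $\mathcal M$ halts, then for some $n$ the space $\mathbb R^d\otimes\mathbb R^n$ contains $mn$ orthonormal eigenvectors of $D$.

(b) Suppose $\mathcal M$ does not halt. Let $(z_j)_{j\in\mathcal J}$ be a random orthonormal family in $\mathbb R^d\otimes\mathbb R^n$, and let $u_j>0$ be random numbers with
$$\tfrac1n\mathbb E\sum_{j\in\mathcal J}|u_jDz_j-z_j|^2\le\omega.$$
Then $\mathbb E|\mathcal J|/n\le m-\alpha$.

*Proof.* For (a), take the vectors $\varphi_v\otimes y$, where $y$ runs through an orthonormal basis of the range of $\Pi_v$ from Lemma 4(a).

For (b), note that for $u>0$ at most one $v$ satisfies $|ur_v-1|<\gamma/12$. Indeed, one such index forces $u>1/6$, while two force $u\gamma<\gamma/6$. Writing $z=\sum_v\varphi_v\otimes y_v$, we have
$$uDz-z=\sum_v(ur_v-1)\varphi_v\otimes y_v.$$
Since the $\varphi_v$ form a basis, $z$ is within distance $O(|uDz-z|)$ of $\varphi_v\otimes\mathbb R^n$ for some $v$.

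Assign such a label $v$ to each $z_j$. Let $E_v$ be the projection onto the span of the vectors labelled $v$, and let $F_v=\varphi_v\varphi_v^\top\otimes I_n$. Then $\|(I-F_v)E_v\|_2^2=O(\omega)$. Write
$$F_vE_vF_v=\varphi_v\varphi_v^\top\otimes\Pi_v,\qquad0\preceq\Pi_v\preceq I_n.$$
We have $\tau(\Pi_v)=\tau(E_v)-O(\omega)$ and $\|E_v-F_vE_vF_v\|_2=O(\sqrt\omega)$. Since $E_vE_w=0$ for $v\ne w$,
$$\langle\varphi_v,\varphi_w\rangle^2\,\tau(\Pi_v\Pi_w)=O(\sqrt\omega).$$
The inner product is nonzero on edges. For small $\omega$, the inequality $\mathbb E|\mathcal J|/n>m-\alpha$ would therefore contradict Lemma 4(b). ∎

## 3. The Gaussian channel and a coding scheme

Let $\varepsilon>0$ be a small rational number, to be fixed in Section 5. Put $\eta=\varepsilon^2$ and $S=\eta^{-2}$. The inputs are $A,B\in\mathbb R^d$, and the outputs are
$$Y=(A+B+N_1,\ \varepsilon DA+N_2),\qquad Z=(A-B+N_3,\ \varepsilon B+N_4),\tag{2}$$
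with independent standard Gaussian noises. We use the same letters for blocks of length $n$, so that $A,B\in\mathbb R^d\otimes\mathbb R^n$. Define
$$P=D^\top D,\qquad q(a)=|Da|^2+|(D-I)a|^2+|a|^2,$$
$$\bar q=\tfrac1n\mathbb E\,q(A),\qquad \ell=\tfrac1n\mathbb E|(D-I)A|^2,\qquad L(p)=\tfrac d2\log S+\tfrac\eta4(p+2d).$$
From $\|D-2I\|\le\xi$ we get $\|P\|\le5$ and
$$\bar q\le6(1+\xi)^2(1-\xi)^{-2}\ell\le9\ell.\tag{3}$$

Suppose $A,B_c,B_p$ are independent and $B=B_c+B_p$. Use independent random codebooks for the three layers, treating a block as one symbol. Each receiver first decodes $B_c$, treating the other layers as noise, and then decodes its own private layer. This special case of the Han–Kobayashi scheme [3, 5] achieves the sum rate
$$\mathcal R=\tfrac1n\Big[\min\{I(B_c;Y),I(B_c;Z)\}+I(A;Y|B_c)+I(B_p;Z|B_c)\Big].\tag{4}$$

**Lemma 6.** Let $(z_j)_{j\in\mathcal J}$ be orthonormal eigenvectors of $D$ in $\mathbb R^d\otimes\mathbb R^n$. There are independent centered Gaussian vectors $A,B_c,B_p$ with $\operatorname{Cov}A\preceq I$ and $\operatorname{Cov}B=SI$ such that
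$$\bar q\ge6|\mathcal J|/n,\qquad\mathcal R\ge L(\bar q)-5d\eta^2.$$

*Proof.* Let $A=\sum_ja_jz_j$ with independent Gaussian coefficients. If $z_j$ has eigenvalue $r$, give $a_j$ variance $k=1/(r-1)$. Let $B\sim N(0,SI)$, and let $B_c$ be its projection onto the span of the $z_j$. In an orthonormal basis extending $(z_j)$, the channel with these inputs splits into independent coordinates.

On the coordinate $z_j$, with scalar inputs $a,b$, we have $1+k=rk$ and
$$I(a,b;Y)=\tfrac12\log\big((1+S)(1+\eta r^2k)+k\big),$$
$$I(a;Y|b)+I(b;Z)=\tfrac12\log\big((1+k)(1+\eta r)\big)+\tfrac12\log\Big(1+S\,\frac{1+\eta rk}{1+k}\Big).$$
Since $r+rk=r^2k$, both are at least $\frac12\log(S(1+\eta r^2k))$. Each remaining coordinate contributes at least $\frac12\log(S(1+\eta))$ to $I(B_p;Z|B_c)$.

The coordinate $z_j$ contributes $k(r^2+(r-1)^2+1)=2r^2k-2$ to $n\bar q$, and $4\le r^2k\le4.1$. The lemma follows by summing over coordinates and using $\log(1+x)\ge x-x^2/2$. ∎

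## 4. The converse

Let $X=(A,B)$ be any finitely supported input of any block length $n$. We allow $A$ and $B$ to be dependent. Put
$$\Phi=\tfrac1n\big[I(A;Y)+I(B;Z)-I(A;B)\big],\qquad
\beta=\tfrac d2\log\Big(1+\frac{\mathbb E|A|^2+\mathbb E|B|^2}{dn}\Big).$$

**Proposition 7.** One can compute rationals $\kappa\in(0,1/72]$ and $\eta_0>0$ with the following property. If $\mathcal M$ does not halt and $\eta\le\eta_0$, then every such input satisfies
$$\Phi\le\beta+\tfrac\eta4(\bar q+2d)-\kappa\eta(\bar q-6m+3\alpha)+4d\eta^2.$$

Throughout the proof assume $\eta\le1/100$, and define the deficit
$$\Gamma=\beta+\tfrac\eta4(\bar q+2d)-\Phi.$$
We show that $\Gamma$ is essentially nonnegative, and that a small deficit forces $\bar q\le6m-3\alpha$.

### 4.1 Gaussian observations

For a $2d\times2d$ matrix $M\succeq0$, let
$$\Xi_M=MX+\zeta,\qquad\zeta\sim N(0,M\otimes I_n),\qquad f(M)=\tfrac1nI(X;\Xi_M).$$
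An observation $HX+N$ with standard noise is equivalent to $\Xi_{H^\top H}$. The precision matrices $M$ of independent observations add. We use two standard facts.

**(F1)** The function $f$ is continuous, nondecreasing and concave on the positive semidefinite cone. At $M\succ0$, its derivative in direction $M'$ is $\frac12\tau(M'\operatorname{Cov}(X|\Xi_M))$. See [21, 22].

**(F2)** For every, possibly randomized, estimator $\psi$,
$$f(M+H^\top H)-f(M)\le\tfrac1{2n}\mathbb E|HX-\psi(\Xi_M)|^2.$$
This follows from the chain rule and the Gaussian maximum entropy bound.

For $d\times d$ precision matrices, define $f_A$ in the same way, using observations of $A$ and mutual information conditional on $B$. Define $f_B$ symmetrically. Both satisfy the conditional forms of (F1) and (F2). The chain rule gives
$$J(M):=\tfrac1nI(A;B|\Xi_M)=\tfrac1nI(A;B)+f_A(M_{AA})+f_B(M_{BB})-f(M)\ \ge0.\tag{5}$$

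An additional observation $\Xi'$ of $A$ alone satisfies $I(A;B|\Xi,\Xi')\le I(A,\Xi';B|\Xi)=I(A;B|\Xi)$, and likewise for $B$. Hence adding a block-diagonal positive semidefinite matrix to $M$ does not increase $J(M)$.

The outputs (2) have precision matrices
$$M_Y=M_++\eta\begin{pmatrix}P&0\\0&0\end{pmatrix},\qquad
M_Z=M_-+\eta\begin{pmatrix}0&0\\0&I\end{pmatrix},\qquad
M_\pm=\begin{pmatrix}I&\pm I\\\pm I&I\end{pmatrix}.$$
Since $I(A;Y)/n=f(M_Y)-f_B(I)$ and $I(B;Z)/n=f(M_Z)-f_A(I)$,
$$\Phi=f(M_Y)+f(M_Z)-f(I)-J(I).\tag{6}$$

Maximum entropy and the parallelogram law give $f(M_+)+f(M_-)\le2\beta$. Apply (F2), estimating $DA$ by $0$ at the first receiver and $B$ by $-(A-B+N_3)$ at the second. This yields
$$\tfrac12\big(f(M_Y)+f(M_Z)\big)\le\beta+\tfrac\eta4(\bar q-\ell+d).\tag{7}$$

### 4.2 The deficit controls posterior dependence

Set
$$G=I-\tfrac\eta2D,\qquad
\Delta=\begin{pmatrix}\frac\eta2P&G^\top\\G&-\frac\eta2I\end{pmatrix},\qquad H_\pm=(D,\ \pm I).$$
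Direct calculation gives
$$M_Y=(I+\Delta)+\tfrac\eta2H_+^\top H_+,\qquad M_Z=(I-\Delta)+\tfrac\eta2H_-^\top H_-.$$
Moreover, $I\pm\Delta\succeq(1-7\eta)M_\pm$. This follows from the inequalities
$$\tfrac12|Da+b|^2\le|(D-I)a|^2+|a+b|^2\le|Da|^2+|a+b|^2,$$
$$\tfrac12|Da-b|^2\le\tfrac34|(D-I)b|^2+\tfrac32|D(a-b)|^2\le|b|^2+7|a-b|^2.$$
So from $\Xi_{I\pm\Delta}$ one can simulate $A\pm B+N/\sqrt{1-7\eta}$. Use this as the estimator of $DA\pm B$ in (F2). It follows that
$$f(M_Y)-f(I+\Delta)\ \text{ and }\ f(M_Z)-f(I-\Delta)\ \text{ are at most }\ \tfrac\eta4(\ell+d)+4d\eta^2.\tag{8}$$

Define
$$\sigma=J(I)+f(I)-\tfrac12\big(f(I+\Delta)+f(I-\Delta)\big).$$
By concavity, $\sigma\ge0$. Combining (6), (7) and (8) gives
$$\Gamma\ge\sigma-4d\eta^2.\tag{9}$$
Finally, (5) and the concavity of $f_A$, $f_B$ and $f$ give
$$J(I+s\Delta)+J(I-s\Delta)\le2\sigma\qquad(0\le s\le1).\tag{10}$$

### 4.3 Two posterior covariance matrices

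For $t\ge1$, let $\zeta_A$ and $\zeta_B$ each have law $N(0,tI)$, independently of $X$. Define
$$\hat A=\mathbb E[A\,|\,B,\,tA+\zeta_A],\qquad e_A=\hat A-A,\qquad
U=\mathbb E\big[\operatorname{Cov}(A\,|\,B,\,tA+\zeta_A)\,\big|\,X\big].$$
Define $\hat B$, $e_B$ and $V$ symmetrically. Then $U$ and $V$ are positive semidefinite $dn\times dn$ matrices depending on $X$. We have $\tau(U)=\mathbb E|e_A|^2/n\le d$, and likewise for $V$.

From (5) and (6),
$$\begin{aligned}2\Phi+J(M_Y)+J(M_Z)={}&f(M_Y)+f(M_Z)\\&+f_A(I+\eta P)-f_A(I)+f_B(I+\eta I)-f_B(I).\end{aligned}$$
By monotonicity and (F2),
$$\begin{aligned}f_A(I+\eta P)-f_A(I)&\le[f_A(tI+\eta P)-f_A(tI)]+[f_A(tI)-f_A(I)]\\&\le\tfrac\eta2\tau(PU)+\tfrac d2(t-1),\end{aligned}$$
and similarly for $f_B$. Together with (7) and $J\ge0$, this gives
$$\Gamma\ge\tfrac\eta4\big(\ell+d-\tau(PU)-\tau(V)\big)-\tfrac d2(t-1).\tag{11}$$
Taking $t=1$ and using (3), we obtain in particular
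$$\Gamma\ge\tfrac\eta4(\bar q/9-5d).\tag{12}$$

The Jacobian of $\hat A$ with respect to $\zeta_A$ is the posterior covariance of $A$. Gaussian integration by parts therefore gives $\mathbb E[e_A\zeta_A^\top|X]=tU$. In other words, conditionally on $X$, the degree-one Hermite component of $e_A$ is $U\zeta_A$. Similarly, that of $e_B$ is $V\zeta_B$. Since $t\ge1$, Bessel's inequality gives
$$\|U\|_2^2\le\tau(U),\qquad\|V\|_2^2\le\tau(V).\tag{13}$$

Apply the same inequality to $De_A+(D-I)A$, whose degree-one component is $DU\zeta_A$. Since $\mathbb E\,e_Ae_A^\top=\mathbb EU$ and $\mathbb E\,e_AA^\top=-\mathbb EU$, we get
$$\|DU\|_2^2\le\tfrac1n\mathbb E|De_A+(D-I)A|^2=\ell-\tau(PU)+2\tau(DU).\tag{14}$$

### 4.4 A small deficit makes $U$ and $V$ almost orthogonal

Let $0<s\le1/4$, and suppose that
$$\eta\le s^5,\qquad\Gamma\le s^5\eta.\tag{15}$$
By (9), $\sigma=O(s^5\eta)$. We claim that for some $t\in[1+3s\eta,\,1+4s\eta]$,
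$$\tau(UV)=O(s).\tag{16}$$

For $t$ in this interval, put
$$M_t^\pm=\begin{pmatrix}tI&\pm sG^\top\\\pm sG&tI\end{pmatrix}\succ0,\qquad\Xi^\pm=\Xi_{M_t^\pm}.$$
The matrix $M_t^\pm-(I\pm s\Delta)$ is block-diagonal and positive semidefinite. By (10), the function $j(t)=J(M_t^+)+J(M_t^-)$ therefore takes values in $[0,2\sigma]$.

Take $(\zeta_A,\zeta_B)$ to be the two blocks of the noise in $\Xi^\pm$. Given $B$, the vector $tA+\zeta_A$ is a sufficient statistic for $A$. Thus $\hat A=\mathbb E[A|\Xi^\pm,B]$, and likewise $\hat B=\mathbb E[B|\Xi^\pm,A]$. By (5), (F1) and Pythagoras,
$$-j'(t)=\frac1{2n}\sum_\pm\Big(\mathbb E\big|\hat A-\mathbb E[A|\Xi^\pm]\big|^2+\mathbb E\big|\hat B-\mathbb E[B|\Xi^\pm]\big|^2\Big).$$
By the mean value theorem, this is at most $2\sigma/(s\eta)=O(s^4)$ at some $t$ in the interval. Fix that $t$.

The error $e_A$ is orthogonal to every function of $(\Xi^\pm,B)$, and in particular to $B-\mathbb E[B|\Xi^\pm]$. Under each of the two noise laws, Cauchy–Schwarz therefore gives
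$$c_\pm:=\tfrac1n\mathbb E\langle e_A,e_B\rangle=\tfrac1n\mathbb E\big\langle e_A,\ \hat B-\mathbb E[B|\Xi^\pm]\big\rangle=O(s^2).\tag{17}$$

We now compute $c_\pm$ by Hermite expansion, conditionally on $X$. As functions of $(X,\zeta_A)$ and $(X,\zeta_B)$ respectively, $e_A$ and $e_B$ do not depend on the sign. Only the cross-covariance $\mathbb E\,\zeta_B\zeta_A^\top=\pm sG$ does.

After rotating by a singular value decomposition of $G$, the noises consist of independent pairs with correlations at most $2s$ in absolute value. Hence Hermite components of different degrees are uncorrelated, and components of degree $k$ have correlation at most $(2s)^k$. Since $\mathbb E|e_A|^2$ and $\mathbb E|e_B|^2$ are at most $dn$,
$$c_\pm=c_0\pm s\,\tau(UVG)+O(s^2),$$
where the degree-zero term $c_0$ is the same for both signs. Subtracting and using (17) gives $\tau(UVG)=O(s)$. By (13), $\tau(UV)-\tau(UVG)=\frac\eta2\tau(UVD)=O(\eta)$. This proves (16).

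### 4.5 Extracting approximate eigenvectors

Continue to assume (15), with $t$ as above. Let $(z_j)$ be an orthonormal eigenbasis of $U$, with eigenvalues $u_j$. Put
$$\mathcal J=\{j:u_j\ge\sqrt s\},\qquad E=\sum_{j\in\mathcal J}z_jz_j^\top.$$
Since $E\preceq U/\sqrt s$, (16) gives $\tau(EV)=O(\sqrt s)$. Using (13),
$$d-\tau(V)\ge\|I-V\|_2^2\ge\tau\big(E(I-V)^2\big)\ge\tau(E)-O(\sqrt s).$$
On the other hand, (11) and (15) give $\ell+d-\tau(PU)-\tau(V)\le O(s)$. Therefore
$$\ell-\tau(PU)+\tau(E)\le O(\sqrt s).\tag{18}$$

By (14), it follows that $\|DU\|_2^2-2\tau(DU)+\tau(E)\le O(\sqrt s)$. The left side equals
$$\frac1n\mathbb E\sum_{j\in\mathcal J}|u_jDz_j-z_j|^2+\frac1n\mathbb E\sum_{j\notin\mathcal J}\big(u_j^2|Dz_j|^2-2u_j\langle z_j,Dz_j\rangle\big).$$
Each term of the second sum is at least $-5\sqrt s$. Hence
$$\tfrac1n\mathbb E\sum_{j\in\mathcal J}|u_jDz_j-z_j|^2=O(\sqrt s).\tag{19}$$

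Suppose $\mathcal M$ does not halt. For small $s$, Lemma 5(b) gives $\tau(E)\le m-\alpha$. By (19) and Cauchy–Schwarz,
$$\tau(PU)=\tfrac1n\mathbb E\sum_j\langle u_jDz_j,Dz_j\rangle\le(2+\xi)\tau(E)+O(s^{1/4}).$$
Then (18) gives $\ell\le(1+\xi)(m-\alpha)+O(s^{1/4})$. By (3) and (1),
$$\bar q\le6m-4\alpha+O(s^{1/4}).$$
We can therefore compute a rational $s\in(0,1/4]$ for which (15) implies $\bar q\le6m-3\alpha$.

*Proof of Proposition 7.* With this $s$, put $\eta_0=s^5$ and $\kappa=s^5/(90d)$. We must show that $\Gamma\ge\kappa\eta(\bar q-6m+3\alpha)-4d\eta^2$.

- If $\bar q\le6m-3\alpha$, this follows from (9).
- If $6m-3\alpha<\bar q\le90d$, then (15) fails, so $\Gamma>s^5\eta\ge\kappa\eta\bar q$.
- If $\bar q>90d$, then (12) gives $\Gamma\ge\eta\bar q/72\ge\kappa\eta\bar q$.

Since $6m-3\alpha>0$, the required bound holds in every case. ∎

## 5. Proof of Theorem 2

Put $g=\alpha\kappa\eta$. Regard (2) as an interference channel with the constraints $\bar q\le6m$ and $\mathbb E|B|^2/n\le dS$. Let $C$ be its sum capacity.

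If $\mathcal M$ halts, Lemmas 5(a) and 6 give a scheme with $\bar q\ge6m$. The empty family in Lemma 6 gives a scheme with $\bar q=0$. Since $L$ is affine, time-sharing yields
$$C\ge L(6m)-O(\eta^2).\tag{20}$$

Suppose $\mathcal M$ does not halt. The codewords $A,B$ of any code are independent and finitely supported. By Fano's inequality, the sum rate of reliable codes is at most $\Phi+o(1)$. The constraints give $\beta\le\frac d2\log S+O(\eta^2)$. Since $\kappa<1/4$ and $\bar q\le6m$, Proposition 7 yields
$$C\le L(6m)-3g+O(\eta^2).\tag{21}$$

For Section 6 we also record a version with costs in place of constraints. Define
$$c_1(a)=\eta(\tfrac14-\kappa)q(a)+\frac{|a|^2}{2S},\qquad c_2(b)=\frac{|b|^2}{2S},\qquad\Theta=\tfrac d2(\log S-1+\eta)+6m\kappa\eta,$$
and let $\bar c=\frac1n\sum_i\mathbb E[c_1(A_i)+c_2(B_i)]$. If $\mathcal M$ halts, the scheme from Lemmas 5(a) and 6 satisfies
$$\mathcal R-\bar c\ge\Theta-O(\eta^2).\tag{22}$$
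If $\mathcal M$ does not halt, apply $\log x\le\log S+x/S-1$ to $\beta$ in Proposition 7. Every finitely supported input then satisfies
$$\Phi-\bar c\le\Theta-3g+O(\eta^2).\tag{23}$$

Now fix $\varepsilon$ so small that $\eta\le\eta_0$ and each $O(\eta^2)$ term in (20)–(23) is at most $g/2$. The bounds (20) and (21) are then computable numbers at least $2g$ apart.

It remains to turn $q$ into an ordinary power constraint. Write $q(a)=a^\top\Omega a$, where $\Omega$ is rational and positive definite. Rational diagonalization and the four-square theorem give a rational $d\times4d$ matrix $\Psi$ with $\Psi\Psi^\top=\Omega^{-1}$. Give sender 1 the input $A'\in\mathbb R^{4d}$ and set $A=\Psi A'$. Since $\min\{|a'|^2:\Psi a'=a\}=q(a)$, the power constraint $6m$ on $A'$ gives the same capacity.

Finally, take $\lceil2/g\rceil$ parallel copies and multiply both power budgets by this number. The sum capacity is multiplied by the same number. The two bounds are now more than $2$ apart, so we can compute a suitable rational $\theta$. ∎

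## 6. Proof of Theorem 1

Let $\nu=g/20$.

### 6.1 Finite alphabets

**Lemma 8.** One can compute finite sets $\mathcal A,\mathcal B\subset\mathbb Q^d$, rounding maps into them, and a finite rational channel $T_0$ with inputs in $\mathcal A\times\mathcal B$ and outputs $Y',Z'$, such that the following hold for all $n$.

(a) Every law on $\mathcal A^n\times\mathcal B^n$ satisfies
$$\tfrac1n\big[I(A;Y')+I(B;Z')-I(A;B)\big]\le\Phi+2\nu.$$

(b) Round the Gaussian inputs of Lemma 6 letter by letter and send them through $T_0$. Replacing $Y,Z$ by $Y',Z'$ lowers each mutual information in (4) by at most $3\nu n$. Rounding raises $\bar c$ by at most $\nu$.

*Proof.* We make three approximations, each costing at most $\nu n$ per mutual information.

*Outputs.* Partition $\mathbb R$ into intervals of length $h$ filling $[-1/h,1/h]$, and two tails. Let $[Y]$ record the cell of each coordinate. Replacing $Y$ by $[Y]$ in a term of (4) loses at most $I(X;Y|[Y])$.

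Bound this quantity by the expected relative entropy to the product of standard normal laws conditioned on the cells. Each coordinate of $Y$ has the form $\mu+N$, where $\mu$ is a centered Gaussian function of $X$ with variance at most $S+1$. On a bounded cell, the log density ratio varies by at most $|\mu|h$, so the relative entropy is at most $|\mu|h$. The two tails contribute at most
$$\mathbb E\big[|\mu(\mu+N)|\,\mathbf 1_{|\mu+N|>1/h}\big]+\Pr(|N|>1/h)\le h\,\mathbb E\big[|\mu|(\mu+N)^2\big]+h^2.$$
There are $2dn$ coordinates, so a computable choice of $h$ makes the loss at most $\nu n$. The same argument applies to $Z$. Quantizing outputs cannot increase the expression in (a).

*Inputs.* Every input letter is centered Gaussian with covariance at most $SI$. Sufficiently fine and wide finite grids make the mean square rounding error uniformly small. This controls the change in the quadratic costs.

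The total variation distance between $N(\mu,I)$ and $N(\mu',I)$ is at most $|\mu-\mu'|$. So the quantized outputs under rounded and unrounded inputs can be coupled to differ at each time with probability at most $\delta$, for any prescribed $\delta\in(0,1/2)$. By Fano's inequality, each mutual information changes by at most $n(h_2(\delta)+\delta\log|\mathcal Y|)$. Here $h_2$ is binary entropy and $\mathcal Y$ is the output alphabet already fixed. Choose $\delta$ to make this at most $\nu n$.

*Probabilities.* Approximate the resulting computable transition probabilities by rational ones. The same coupling argument, now valid for every input law, bounds the change in each mutual information by $\nu n$. ∎

### 6.2 Charging for costs and for cooperation

We add two components to each link of $T_0$. One converts input cost into lost rate. It is a variant of the constraint-removal device of [7]. The other charges a joint encoder for any part of $A$ not determined by the first message, and likewise for $B$.

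Choose an integer $\Lambda\ge\max(|\mathcal A|,|\mathcal B|)/\nu$, a rational $p\in(0,1)$ with $p\log(2|\mathcal A||\mathcal B|)\le\nu$, and a rational upper bound $c_*$ for the costs on $\mathcal A$ and $\mathcal B$. Choose nonnegative integers $\lambda_1(a)$ with
$$\big|p\lambda_1(a)\log2-(c_*-c_1(a))\big|\le\nu,$$
and choose $\lambda_2(b)$ likewise.

The first input of the new channel $T_1$ is a triple $(a,k,w)$. Here $a\in\mathcal A$, $k\in\mathbb Z_\Lambda$, and $w$ is a bit string of length $\max\lambda_1$. At each use, receiver 1 obtains:

1. the output $Y'$ of $T_0$;
2. a fresh uniformly random function $\pi:\mathcal A\to\mathbb Z_\Lambda$, together with $\tilde k=k+\pi(a)$;
3. with probability $p$, the first $\lambda_1(a)$ bits of $w$, and otherwise an erasure.

The second input and receiver are defined symmetrically. All the new channel randomness is independent. The channel $T_1$ is finite, memoryless and rational. Put $C_0=2\log\Lambda+2c_*$.

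**The halting case.** Use the rounded scheme of Lemma 8(b), and add independent uniform symbols $k,w$ to each user's private layer. Given $B_c$ and its own Gaussian private layer, a receiver knows its own rounded input. By the chain rule, user 1's private mutual information therefore increases by at least
$$n\log\Lambda+p\log2\sum_i\mathbb E\,\lambda_1(A_i),$$
where $A_i$ is the rounded letter. The same holds for user 2. The mutual informations of the common layer do not decrease. From (22),
$$C_{\rm IC}(T_1)\ge(\mathcal R-9\nu)+C_0-(\bar c+\nu)-2\nu\ge\Theta+C_0-g/2-12\nu.\tag{24}$$

For the converse we need a hashing inequality.

**Lemma 9.** Let $(K,A)$ have any law on $\mathbb Z_\Lambda^n\times\mathcal A^n$. Let $\pi=(\pi_1,\dots,\pi_n)$ be independent uniformly random functions, independent of $(K,A)$, and set $\tilde K_i=K_i+\pi_i(A_i)$. Then
$$H(\tilde K|\pi)\ge H(A)-n\nu.$$

*Proof.* Two fixed pairs $(k,a)$ and $(k',a')$ give the same $\tilde K$ with probability at most $\Lambda^{-d_H(a,a')}$, where $d_H$ is Hamming distance. Jensen's inequality over $\pi$ gives
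$$H(\tilde K|\pi)\ge-\mathbb E\log\rho(A),\qquad\rho(a)=\sum_{a'}\Pr(A=a')\,\Lambda^{-d_H(a,a')}.$$
The total mass of $\rho$ is at most $(1+|\mathcal A|/\Lambda)^n\le e^{n\nu}$. Nonnegativity of relative entropy finishes the proof. ∎

**The non-halting case.** Consider any broadcast code for $T_1$, with independent messages $W_1,W_2$ and a possibly randomized joint encoder. Let $A,B$ be the blocks it feeds to $T_0$.

The erasure pattern is independent of the messages, the inputs and the other output components. Given that pattern, the third output of receiver 1 has entropy at most
$$\sum_ip\big(\log|\mathcal A|+\mathbb E\lambda_1(A_i)\log2\big)\le\sum_i\big(c_*-\mathbb Ec_1(A_i)+2\nu\big).$$
Applying Lemma 9 conditionally on $(W_1,Y')$ gives
$$\begin{aligned}
I(W_1;Y',\pi,\tilde K)-n\log\Lambda-n\nu
&\le I(W_1;Y')-H(A|W_1,Y')\\
&=I(W_1,A;Y')-H(A|W_1)\\
&\le I(A;Y')+I(W_1;B|A)-H(A|W_1).
\end{aligned}$$
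The last step is data processing. The symmetric bounds hold for receiver 2. Since the messages are independent,
$$I(A;B)+I(W_1;B|A)+I(W_2;A|B)\le I(W_1,A;W_2,B)\le H(A|W_1)+H(B|W_2).$$

Add the bounds for the two receivers and apply Fano's inequality. For reliable codes,
$$R_1+R_2\le\tfrac1n\big[I(A;Y')+I(B;Z')-I(A;B)\big]-\bar c+C_0+6\nu+o(1).$$
Lemma 8(a) and (23) now give
$$C_{\rm BC}(T_1)\le\Theta+C_0-5g/2+8\nu.\tag{25}$$

The right sides of (24) and (25) are computable and differ by $2g-20\nu=g$. Let $T$ consist of $\lceil2/g\rceil$ parallel copies of $T_1$. Both sum capacities are multiplied by the number of copies, so the two bounds are now at least $2$ apart. We can therefore compute a rational $\theta$ as required. Every parameter was computed from the game, without knowing whether $\mathcal M$ halts. ∎
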